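\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Mh}{\widehat{M}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ric}{Ric}

\title[Connections and abelian fundamental groups]{Affine connections on complex manifolds with abelian fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

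\begin{document}
\begin{abstract}
We prove that a compact complex manifold with a holomorphic affine connection and virtually abelian fundamental group has a finite cover with a flat affine structure. If the group is virtually cyclic, the cover can be taken to be a linear Hopf manifold; if the canonical bundle is trivial, a torus. No hypothesis is made on the algebraic dimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Dumitrescu and McKay \cite{DM} proposed that compact complex manifolds with holomorphic geometric structures should be classified through the action of the fundamental group on the universal cover. We carry this out for holomorphic affine connections, that is, holomorphic connections on the tangent bundle, when the group is virtually abelian.

In the K\"ahler case, only finite unramified quotients of tori carry such connections \cite{IKO}. Outside that case there are many more examples with abelian fundamental group. The simplest are the \emph{linear Hopf manifolds} $(\C^n\setminus\{0\})/\langle\gamma\rangle$, where $n\ge2$ and $\gamma$ is a linear contraction. Others occur among the manifolds of \cite{Mee}. These examples have flat affine structures, although they may also carry connections which are not flat. By contrast, a compact quotient of $\SL(2,\C)$ by a lattice has holomorphic affine connections but no flat affine structure \cite{Du09}.

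Earlier work on the relation between connections and the fundamental group aimed at the conjecture of \cite{DM} that the group is infinite. This was proved in algebraic dimension zero \cite{DM}, where it extends to Cartan geometries of algebraic type \cite{BDM}. It was also proved for holomorphic Riemannian metrics, and in algebraic dimension one when the canonical bundle is trivial \cite{BD16,BD19}. Once a flat structure is \emph{given}, abelian holonomy can be studied by the methods of \cite{FGH}; for flat connections on Hopf manifolds see \cite{OV}. Our purpose is to produce the flat structure, in any algebraic dimension.

\section{Main results}

Manifolds are connected, and finite covers are unramified.

\begin{theorem}\label{thm:main}
Let $M$ be a compact complex manifold with virtually abelian fundamental group. If $M$ admits a holomorphic affine connection, then a finite cover of $M$ admits a flat torsion-free holomorphic affine connection.
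\end{theorem}

The flat structure has a normal form, described below, which gives two uniformization theorems.

\begin{theorem}\label{thm:hopf}
Let $M$ be a compact complex manifold of positive dimension with a holomorphic affine connection. If $\pi_1(M)$ is virtually cyclic, then it is infinite, and a finite cover of $M$ is a linear Hopf manifold.
\end{theorem}

\begin{theorem}\label{thm:torus}
Let $M$ be a compact complex manifold with a holomorphic affine connection and virtually abelian fundamental group. Then some finite cover of $M$ either is a torus or has a nonzero effective anticanonical divisor. The first case occurs if $K_M$ is pseudoeffective, in particular if $K_M$ is trivial or $M$ carries a holomorphic Riemannian metric.
\end{theorem}

The proof is an induction, for which we need foliations. Let $\F$ be a nonsingular holomorphic foliation of $M$. A \emph{transverse connection} is a holomorphic affine connection on the local leaf spaces of $\F$, invariant under holonomy.

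\begin{definition}
A \emph{standard affine structure} transverse to $\F$ is a holomorphic submersion $(y,z)\colon\Mt\to Y\times V$ from the universal cover to a product of complex vector spaces, such that:
\begin{enumerate}
\item the components of its fibers are the leaves of the lift of $\F$;
\item it is equivariant for an action of $\pi_1(M)$ by translations on $Y$ and by linear maps on $V$;
\item every linear form on $V$ which is an eigenvector of $\pi_1(M)$ vanishes somewhere on $z(\Mt)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:foliated}
Let $M$ be a compact complex manifold with virtually abelian fundamental group. Every nonsingular holomorphic foliation of $M$ with a transverse connection has, on a finite cover, a transverse standard affine structure.
\end{theorem}

Theorem~\ref{thm:main} is the case of the foliation by points.

Section~\ref{sec:slopes} shows that a large gap among the slopes of the normal bundle lets us enlarge the foliation. Section~\ref{sec:killing} uses Killing fields to map $M$ to a projective variety, and Section~\ref{sec:base} shows that this variety is a point if there is no gap. Section~\ref{sec:linear} recovers a standard structure from one for the enlarged foliation, and proves the four theorems. Section~\ref{sec:conclusion} gives a counterexample to a second conjecture of \cite{DM}, together with an open question.

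\section{Slopes of basic sheaves}\label{sec:slopes}

From now on $M$ is compact of dimension $n$, the group $\Gamma=\pi_1(M)$ is abelian, and $\F$ has codimension $q$ and a transverse connection $\nabla$. By symmetrizing, we make $\nabla$ torsion-free. It induces a holomorphic connection on the normal bundle $Q=TM/T\F$.

A tensor, coherent sheaf or morphism is \emph{basic} if it is pulled back from the local leaf spaces, compatibly on overlaps. Flat bundles are basic. Sheaves are taken torsion-free, and are identified when they agree in codimension one.

A \emph{polarization} of $M$ is a degree function
\[
\deg E=\int_{\Mh}c_1(\sigma^*\det E)\wedge\omega^{n-1},
\]
where $\sigma\colon\Mh\to M$ is a smooth modification, $\omega$ is a Gauduchon metric on $\Mh$, and $c_1$ is the Bott--Chern class. The degree is positive on nonzero effective divisors, zero on unitary flat line bundles, and bounded above on the subsheaves of a given sheaf.

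For basic $E$, let $\mu^+(E)$ be the largest slope of a basic subsheaf and $\mu^-(E)$ the smallest slope of a basic quotient. Basic subsheaves are closed under sums and intersections. So the usual argument \cite{Bru} gives a unique Harder--Narasimhan filtration by basic subsheaves, compatible with finite Galois covers. We always use this filtration. A basic morphism $E\to E'$ vanishes if $\mu^-(E)>\mu^+(E')$.

\begin{lemma}\label{lem:tensor}
For basic sheaves $E_1,E_2$,
\[
\mu^+(E_1\otimes E_2)\le\mu^+(E_1)+\mu^+(E_2),\qquad
\mu^-(E_1\otimes E_2)\ge\mu^-(E_1)+\mu^-(E_2).
\]
\end{lemma}
\begin{proof}
The inequalities are dual. For the first we follow Ramanan and Ramanathan \cite{RR}. Let $r_j=\rk E_j$, and let $W\subset E_1\otimes E_2$ be basic of rank $k$. At general points, the Pl\"ucker line of $W$ lies in one stratum of the instability stratification of $\mathbb{P}\Lambda^k(\C^{r_1}\otimes\C^{r_2})$ under $\SL_{r_1}\times\SL_{r_2}$.

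Kempf's theory \cite{Kem,RR} attaches to each point of this stratum, algebraically and equivariantly, a flag in each $\C^{r_j}$. The flags are trivial on the semistable stratum. Their graded pieces, starting from the smallest subspace, carry rational weights $w_{j1}>w_{j2}>\cdots$. The leading term of the Pl\"ucker vector is semistable for the Levi subgroup twisted by the character $w$. This character lies in the convex hull of the weights of $\Lambda^k(\C^{r_1}\otimes\C^{r_2})$, so
\[
w_{ji}\ge0,\qquad \sum_iw_{ji}\rk(\gr_iE_j)=k.
\]

The flags define filtrations of the $E_j$ by subsheaves. These are basic, being determined pointwise by $W$. A semi-invariant polynomial which is somewhere nonzero on the leading term gives, for some $m>0$, a nonzero morphism
\[
(\det W)^m\longrightarrow\bigotimes_{i,j}(\det\gr_iE_j)^{mw_{ji}}.
\]
Summation by parts yields
\[
\deg W\le\sum_{i,j} w_{ji}\deg\gr_iE_j\le k\bigl(\mu^+(E_1)+\mu^+(E_2)\bigr).\qedhere
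\]
\end{proof}

A parallel subbundle $K\subset Q$ defines a foliation $\F_K$ containing $\F$, with normal bundle $Q/K$. Call $K$ \emph{positive} if $K\ne0$, if $\mu^-(K)>0$ for some polarization, and if $\nabla$ induces a transverse connection for $\F_K$.

The next lemma develops the use of slopes in \cite{BDM}. Let $\sigma\colon\Mh\to M$ be a smooth modification which is locally the product of a leaf with a modification of the leaf space. Then $\F$ lifts to $\Mh$, with conormal bundle $\widehat Q^*\supset\sigma^*Q^*$. For a Gauduchon metric $\omega$ on $\Mh$ put
\[
\kappa(\omega)=\max\bigl(0,\mu^+(\widehat Q^*)\bigr).
\]

\begin{lemma}\label{lem:gap}
If $\mu^+(\sigma^*Q)>2q\,\kappa(\omega)$ for some $\omega$, then $Q$ has a positive subbundle.
\end{lemma}
\begin{proof}
Let $s_1>\dots>s_m\ge-\kappa$ be the slopes of $\sigma^*Q$. Let $i$ be the first index with $s_i-s_{i+1}>2\kappa$, or $i=m$ if there is none. Then $s_i>0$. Let $\widehat K$ be the $i$-th step of the filtration. By Lemma~\ref{lem:tensor}, the second fundamental form and the curvature
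\[
\widehat K\to(\sigma^*Q/\widehat K)\otimes\widehat Q^*,\qquad
\widehat K\otimes\sigma^*Q\otimes\sigma^*Q\to\sigma^*Q/\widehat K
\]
both vanish.

A saturated subsheaf preserved by a holomorphic connection is a subbundle, so $\widehat K=\sigma^*K$ for a parallel subbundle $K$. Since $\nabla$ is torsion-free, the connection on $Q/K$ restricts along $\F_K$ to the Bott connection. Its curvature vanishes on vectors tangent to $\F_K$, so it descends to the leaf spaces.

Finally, for $W\subset K$, the determinant of the saturation of $\sigma^*W$ is $\sigma^*\det W$ plus an effective divisor. Hence $\mu^-(K)\ge s_i$ for the polarization defined by $\omega$.
\end{proof}

The next two sections prove the following alternative.

\begin{proposition}\label{prop:alternative}
After a finite cover, either $Q$ has a positive subbundle, or $\F$ has a transverse standard affine structure with $V=0$.
\end{proposition}

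\section{Killing fields and their invariants}\label{sec:killing}

By a \emph{tensor} we mean a basic holomorphic section, over $M$, of the bundle associated with $Q$ by a rational representation of $\GL_q$. Let $\g$ be the Lie algebra of basic sections of $Q$ over $\Mt$ which preserve $\nabla$ and all tensors. The action of $\Gamma$ on $\g$ defines a flat bundle $\underline{\g}$ on $M$. The map $X\mapsto(X,\nabla X)$ embeds it in $Q\oplus\End Q$.

The following is a transverse form of theorems of Nomizu, Gromov and Dumitrescu \cite{Nom,Gro,Du11}.

\begin{lemma}\label{lem:gromov}
There are pointwise proportional tensors $s_0,\dots,s_k$, not all zero, such that, at a general point, $\g$ spans the kernel $\V\subset Q$ of the differential of the meromorphic map $\pi=[s_0:\dots:s_k]$.
\end{lemma}
\begin{proof}
On the frame bundle of a local leaf space, $\nabla$ defines a parallelism $\{\xi_a\}$. The components of tensors form an algebra $R$ of functions. It is stable under the $\xi_a$ and contains their structure functions. By analyticity, $\mathcal D=\bigcap_{h\in R}\ker dh$ is invariant under the flows of the $\xi_a$, so it is a subbundle.

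The connection $D_{\xi_a}Z=[\xi_a,Z]$ on $\mathcal D$ is flat, because $Z$ kills the structure functions. Its parallel sections are the lifts of the local Killing fields which preserve all tensors. These fields therefore extend to $\Mt$, and $\g$ spans $\mathcal D$.

Finitely many tensors give an equivariant map $\Phi$ from the frame bundle of $Q$ to a representation, with $\ker d\Phi=\mathcal D$ modulo $T\F$ on a dense Zariski open set. Let $S$ be the Zariski closure of its image. By Rosenlicht's theorem \cite{Ros}, finitely many invariant rational functions $h_j$ cut out the orbits in a dense open subset of $S$. The general level sets of the resulting meromorphic functions on $M$ are then spanned by $T\F$ and $\g$.

The ideal of common denominators of the $h_j$ is invariant, so it contains a nonzero finite-dimensional representation. This defines a tensor $s_0\ne0$ such that each $s_j=h_js_0$ is a tensor.
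\end{proof}

Finite covers can only shrink $\g$. After passing to one, we assume that further covers do not change $\g$, and that the Zariski closure of $\Gamma$ in $\GL(\g)$ is connected. Write $\g=\bigoplus\g_\chi$ for the decomposition into generalized eigenspaces of $\Gamma$.

\begin{lemma}\label{lem:characters}
The Lie algebra $\g$ is nilpotent. Each character $\chi$ occurring in $\g$ is the product of a unitary character and $\gamma\mapsto\exp\int_\gamma\alpha$, for a closed holomorphic $1$-form $\alpha$ on $M$. In particular, $\underline\g$ is filtered by flat line bundles which have degree zero for every polarization.
\end{lemma}
\begin{proof}
Take a basis $X_1,X_2,\dots$ of $\g_1$ in which $\Gamma$ is unitriangular. Each $X_1\wedge\dots\wedge X_j$ is $\Gamma$-invariant, so it defines a tensor and is killed by $\g$. Hence $\g_1$ is an ideal on which $\g$ acts nilpotently. In particular,
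\begin{equation}\label{eq:commute}
[\g_1,\g_\chi]\subset\g_1\cap\g_\chi=0\qquad(\chi\ne1).
\end{equation}
A general element of the Lie algebra of the Zariski closure of $\Gamma$ acts on $\g/\g_1$ as an invertible derivation. So $\g/\g_1$ is nilpotent \cite{Jac}, and therefore so is $\g$.

Let $X\in\g$ be an eigenvector with character $\chi\ne1$, spanning a flat line bundle $L$. Repeat the proof of Lemma~\ref{lem:gromov} on the bundle of frames of $Q$ and $L$, with group $\GL_q\times\C^*$, adding to the tensors the section $X$ of $Q\otimes L^{-1}$ and its covariant derivatives. This gives maps $\Phi'$ and $\pi'$.

The infinitesimal symmetries are now the pairs $(X',c)\in\g\times\C$ with $[X',X]=cX$. By \eqref{eq:commute}, $c=0$. So the general level sets of $\Phi'$ are horizontal for the flat connection of $L$. Over a Zariski open part of a general fiber of $\pi'$, such a level set is a principal bundle under an algebraic subgroup of $\GL_q\times\C^*$. The image of this subgroup in $\C^*$ has dimension zero, hence is finite. Thus $L$ has finite monodromy on that fiber.

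Replace $\pi'$ by a holomorphic model $M'\to B'$, with connected fibers and with $B'$ smooth projective. The class $\log|\chi|\in H^1(M',\R)$ vanishes on general fibers, so it comes from a Zariski open subset of $B'$. It also vanishes on a small loop around any divisor of $B'$, since a multiple of that loop lifts to a loop around a divisor of $M'$. So it comes from $H^1(B',\R)$, where it is represented by the real part of a holomorphic $1$-form.
\end{proof}

Let $d$ be the rank of $\pi$. Let $\sigma\colon\Mh\to M$ be the functorial resolution \cite{Wlo} of the graph of $\pi$. By functoriality it is of the kind allowed in Lemma~\ref{lem:gap}, and the fields of $\g$ lift to it.

Let $N^*\subset\widehat Q^*$ be the saturated conormal sheaf of the fibers of $\pi$. By Lemma~\ref{lem:gromov}, $\widehat Q^*/N^*$ embeds in $\sigma^*\underline\g^*$. So Lemma~\ref{lem:characters} gives
\begin{equation}\label{eq:kappa}
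\kappa(\omega)\le\max\bigl(0,\mu^+(N^*)\bigr).
\end{equation}

\begin{lemma}\label{lem:point}
Proposition~\ref{prop:alternative} holds if $d=0$.
\end{lemma}
\begin{proof}
Suppose there is no positive subbundle. Here $\Mh=M$ and $\kappa=0$, so $\deg Q\le0$ by Lemma~\ref{lem:gap}. Take a basis of $\g$ in which $\Gamma$ is triangular, and discard each element which is generically a combination of the earlier ones. The wedge of the remaining $q$ fields is a nonzero section of $\det Q$, twisted by a line bundle of degree zero. It cannot vanish anywhere, so $\g$ spans $Q$ at every point.

Let $G$ be the simply connected group of $\g$, and $H$ the connected subgroup of an isotropy subalgebra. Both are unipotent algebraic groups. There is a $\g$-equivariant developing submersion $\Mt\to G/H$. Since $\Gamma$ normalizes $\g$, it acts on $G/H$ by maps $gH\mapsto a(g)g_0H$, with $a$ an automorphism of $G$. Such maps form an algebraic group.

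After a finite cover, the Zariski closure of $\Gamma$ in that group is connected and abelian. Its Lie algebra consists of $\Gamma$-invariant vector fields. These are tensors on $M$, so they commute with $\g$. Therefore $\Gamma$ acts trivially on $\g$. The elements of $\g$ are then themselves tensors, so $\g$ is abelian. Thus $G/H$ is a vector space on which $\Gamma$ acts by translations.
\end{proof}

\section{Bases of general type}\label{sec:base}

Throughout this section we suppose that $d>0$ and that $Q$ has no positive subbundle. A sequence of lemmas will lead to a contradiction. We use four known results.

\begin{enumerate}
\item[(A)] \cite{Lam} On a compact complex manifold, a $\mathbb Q$-line bundle which has nonnegative degree for every Gauduchon metric is pseudoeffective.
\item[(B)] \cite{CP,BDPP} Let $B$ be smooth projective, and let $\Delta$ be a simple normal crossing divisor with rational coefficients in $[0,1]$. Suppose $K_B+\Delta$ is pseudoeffective. Then the quotient of the orbifold cotangent bundle $\Omega^1(B,\Delta)$ by the saturation of any subsheaf of $\Omega^1_B$ has pseudoeffective determinant.
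\item[(C)] \cite{BCHM,GT} A projective orbifold $\B$ with $K_\B$ big has a birational contraction $\nu$ onto its canonical model. Divisors in the stable base locus of $K_\B$ are contracted. After blowing up $\B$, the map $\nu$ is a morphism and $K_\B=L+E$, where $L$ is the pullback of an ample class and $E\ge0$ is $\nu$-exceptional. The bundle $T\B$ is semistable with respect to $L$.
\item[(D)] \cite{Si88}, and \cite{Si11} for orbifolds. On a compact K\"ahler orbifold, let a stable Higgs bundle of rank $k$ satisfy $2k\,\mathrm{ch}_2=c_1^2$. Then its endomorphism Higgs bundle corresponds to a semisimple representation of the orbifold fundamental group.
\end{enumerate}

On $\Mh$, the tensors $s_j$ generate a basic invertible subsheaf $A\cong\pi^*\OO(1)$ of a sum of tensor products of copies of $\sigma^*Q$ and $\sigma^*Q^*$. By Lemmas~\ref{lem:tensor} and~\ref{lem:gap}, there is an integer $C>0$ with
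\begin{equation}\label{eq:A}
\deg A\le C\kappa(\omega)\quad\text{for every Gauduchon metric $\omega$ on $\Mh$.}
\end{equation}

We next choose a good model of $\pi$, as in \cite[\S1]{Cam}. Stein factorization, flattening and resolution give a smooth modification $u\colon M'\to\Mh$ and a map $f\colon M'\to B$ with connected fibers, where $B$ is smooth projective of dimension $d$. The map $f$ is a submersion over the complement of a simple normal crossing divisor. Every divisor whose image in $B$ has codimension at least two is contracted by $u$. The bundle $u^*A$ comes from a semiample and big line bundle on $B$, which we also call $A$.

For a prime divisor $D\subset B$, let $m(D)$ be the least multiplicity of a component of $f^*D$ dominating $D$. Call the components which achieve it \emph{minimal}, and put $\Delta=\sum(1-1/m(D))D$. At a general point of a component of multiplicity $m$, the map $f$ reads $(x_1^m,x_2,\dots,x_d)$, and the conormal sheaf is spanned by $dx_1,\dots,dx_d$. So orbifold forms on $(B,\Delta)$ pull back without poles. Along a minimal component, $(x_1,\dots,x_d)$ is an orbifold chart.

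\begin{lemma}\label{lem:big}
The divisor $K_B+\Delta$ is big.
\end{lemma}
\begin{proof}
We adapt the threshold argument of Campana and P\u aun \cite{CP}. Let $t>0$ be rational, with $K_B+\Delta+tA$ pseudoeffective. We claim that $K_B+\Delta+(t-1/C)A$ is pseudoeffective. Starting from a large $t$ with $Ct\notin\mathbb Z$ and iterating, we reach a negative coefficient of $A$, which proves the lemma.

Fix $\omega$, and let $W\subset N^*$ be the first step of the Harder--Narasimhan filtration. The Lie derivative gives a basic morphism $\sigma^*\underline\g\otimes W\to N^*/W$, which vanishes by Lemma~\ref{lem:characters}. So $W$ is constant along general fibers of $f$, and generically comes from a subsheaf $W_B\subset\Omega^1_B$.

Represent $tA$ by a general divisor with small coefficients, add it to $\Delta$, and apply (B). Adding this divisor increases the determinant of a quotient by at most $tA$. Hence $\det(\Omega^1(B,\Delta)/W_B)+tA$ is pseudoeffective. Pull back by $f$ and push forward by $u$. By the local description above, $\det(N^*/W)+tA$ is pseudoeffective on $\Mh$. For the same reason, so is $\det N^*+tA$. With \eqref{eq:kappa} we get
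\[
\kappa(\omega)\le\deg(\det N^*+tA).
\]
By \eqref{eq:A} and (A), $\det N^*+(t-1/C)A$ is pseudoeffective on $\Mh$.

The same then holds for the conormal sheaf on $M'$, since $d$-forms pull back holomorphically. Over a Zariski open subset of $B$, the plurisubharmonic weights are constant on the fibers of $f$. They descend to weights for $K_B+\Delta+(t-1/C)A$. Minimal components show that these are bounded above near the general points of each divisor of $B$. So they extend to $B$, which proves the claim.
\end{proof}

Let $\rho=\sigma u\colon M'\to M$. If $s$ is a section of $m(K_B+\Delta)$, then $f^*s$ is a section of $(\Omega^d)^{\otimes m}$ which is holomorphic away from the divisors contracted by $\rho$. So it is the pullback of a holomorphic section on $M$. This has two consequences.

First, $\ker d\rho\subset\ker df$ over the Zariski open set $B^\circ\subset B\setminus\Delta$ where $f$ is a submersion and a fixed such $s$ is nonzero. So $f$ is constant on each fiber of $\rho$ which meets $f^{-1}(B^\circ)$. It descends to a \emph{proper} submersion $M^\circ\to B^\circ$ on a Zariski open subset of $M$, which we still call $f$. On $M^\circ$, the kernel $\V$ is a subbundle and $N=Q/\V=f^*TB$.

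Second, let $D\subset B$ be a divisor which is not contracted in the canonical model of the orbifold $(B,\Delta)$. Choose $s$ not vanishing along $D$. Consider a general point of a minimal component over $D$, and the saturation of the conormal sheaf inside $\rho^*\Omega^1_M$. Its map to the span of $dx_1,\dots,dx_d$ has nonvanishing determinant, because $f^*s\ne0$ there. Therefore:
\begin{enumerate}
\item[$(*)$] Holomorphic sections of $Q$, and holomorphic endomorphisms of $Q$ preserving $\V$, induce tensors which are holomorphic in the orbifold chart $(x_1,\dots,x_d)$.
\end{enumerate}

Let $\Mt^\circ$ be the preimage of $M^\circ$ in $\Mt$. Call a section of $N$ or of $\End N$ over $\Mt^\circ$ \emph{regular} if it is induced by a holomorphic section of $Q$, or by a holomorphic endomorphism of $Q$ preserving $\V$, defined on all of $\Mt$.

\begin{lemma}\label{lem:bochner}
After shrinking $B^\circ$, there is a K\"ahler metric $\beta$ on $B^\circ$ with $\Ric\beta=-\beta$ and with the following property. Let $\tau$ be a regular section which $\Gamma$ multiplies by a unitary character. If $\tau$ takes values in $N$, then $\tau=0$. If $\tau$ takes values in $\End N$, then $\tau$ is parallel for the pullback of the Levi-Civita connection of $\beta$.
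\end{lemma}
\begin{proof}
We use the approximation method of Guenancia and Taji \cite{Gue,GT}. Let $\B$ be a blow-up of $(B,\Delta)$ as in (C). Let $E_i=\{e_i=0\}$ be the $\nu$-exceptional divisors, with curvature forms $\Theta_i$, and write $E=\sum a_iE_i$. Note that $E_i\cdot L^{d-1}=0$.

Choose an orbifold K\"ahler form $\beta_0$, a semipositive form $\beta_L\in c_1(L)$, and a volume form $\Omega$ with Ricci form $-\beta_L-\sum a_i\Theta_i$. Solve
\[
\beta_{t,\varepsilon}^d=e^{\varphi}\prod_i(|e_i|^2+\varepsilon^2)^{a_i}\,\Omega,\qquad
\beta_{t,\varepsilon}=\beta_L+t\beta_0+dd^c\varphi .
\]
Since $a_i\ge0$, the maximum principle estimates of Yau \cite{Yau} and Tsuji \cite{Tsu} apply, unchanged on an orbifold. They give $\beta_{t,\varepsilon}\le C_t\beta_0$ uniformly in $\varepsilon$. They also give smooth bounds and positive lower bounds, uniform in $t$ and $\varepsilon$, on compact subsets of a Zariski open set.

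Put $\eta=\Ric\beta_{t,\varepsilon}+\beta_{t,\varepsilon}$. Then
\[
\eta=t\beta_0-\sum a_i\bigl(\Theta_i+dd^c\log(|e_i|^2+\varepsilon^2)\bigr).
\]
Each bracket is a semipositive form plus $\varepsilon^2\Theta_i/(|e_i|^2+\varepsilon^2)$. By dominated convergence,
\[
\limsup_{\varepsilon\to0}\int|\eta|\,\beta_{t,\varepsilon}^d\le C'\,(t\beta_0+E)\cdot(L+t\beta_0)^{d-1},
\]
and the right side tends to $0$ with $t$. So there is a sequence $\beta_k$ of these metrics, with $t\to0$ and $\int|\eta_k|\beta_k^d\to0$, which converges smoothly on a Zariski open set to a metric $\beta$ with $\Ric\beta=-\beta$.

On each compact fiber of $f$, the section $\tau$ is a holomorphic section of a unitary flat bundle, hence parallel. So locally $\tau$ comes from $B^\circ$, and $v_k=\log(1+|\tau|^2_{\beta_k})$ is a function on $B^\circ$. By $(*)$, it is bounded near the general points of every divisor other than the $E_i$. Along the $E_i$ it has logarithmic growth, because $\tau$ is meromorphic. Hence $v_k+m\sum\log|e_i|^2$ extends to a quasi-plurisubharmonic function on $\B$, for some $m$ independent of $k$. Therefore
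\[
\int_{B^\circ}dd^cv_k\wedge\beta_k^{d-1}\le m\sum_iE_i\cdot\beta_k^{d-1}\longrightarrow0 .
\]

On the other hand, the Bochner formula gives
\[
\tr_{\beta_k}dd^cv_k\ge\frac{|\nabla^{\beta_k}\tau|^2}{(1+|\tau|^2)^2}+\delta\,\frac{|\tau|^2}{1+|\tau|^2}-C''|\eta_k|,
\]
where $\delta=1$ for vector fields and $\delta=0$ for endomorphisms. Integrate and apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:umbilic}
In the local leaf spaces, the fibers of $f$ are totally geodesic. Consequently the formula
\[
\theta(v)w=\nabla_wv\bmod\V
\]
defines a morphism $\theta\colon\V\to\End N$. There are regular, $\beta$-parallel, complementary projectors $p_1,\dots,p_l$ of $N$, permuted by $\Gamma$, such that every $\theta(v)$ is a linear combination of the $p_i$.
\end{lemma}
\begin{proof}
Consider the equivariant map $X\otimes X'\mapsto\nabla_XX'\bmod\V$ on $\g\otimes\g$. If it were nonzero, its first nonzero value along an invariant flag would be a regular section of $N$ which $\Gamma$ multiplies by a character. Multiplying by $\exp(-\int\alpha)$, with $\alpha$ given by Lemma~\ref{lem:characters}, makes the character unitary. This contradicts Lemma~\ref{lem:bochner}. Since $\g$ generically spans $\V$, the first assertion follows.

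The metric $\beta$ has no flat local de Rham factor. So its parallel complex linear endomorphisms are locally combinations of the projectors onto the de Rham factors. Any unital algebra of such endomorphisms is therefore spanned by complementary projectors.

Take a basis $X_1,X_2,\dots$ of $\g$ in which $\Gamma$ is triangular. Suppose we have a $\Gamma$-stable unital algebra of regular parallel endomorphisms, with minimal projectors $p_i$, whose pointwise span contains $\theta(X_1),\dots,\theta(X_{j-1})$. The section $\theta(X_j)$ is regular, being induced by $\nabla X_j$. Traces of regular endomorphisms are locally bounded, so they extend holomorphically to $\Mt$. Hence
\[
\tau=\theta(X_j)-\sum_i\frac{\tr(p_i\theta(X_j))}{\rk p_i}\,p_i
\]
is regular, and $\Gamma$ multiplies it by a character. Rescale $\tau$ as above. It is then parallel by Lemma~\ref{lem:bochner}, and we adjoin it to the algebra. Induction on $j$, starting from the scalars, finishes the proof.
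\end{proof}

The next argument is related to the Lipschitz regularity of geodesic foliations \cite{Zeg}.

\begin{lemma}\label{lem:regular}
The fibers of $f$ on $M^\circ$ are leaves of a nonsingular holomorphic foliation of $M$. Its leaves are compact with finite holonomy. Its leaf space is a compact orbifold $Z$, with $K_Z$ big and with abelian orbifold fundamental group.
\end{lemma}
\begin{proof}
Fix a Hermitian metric on $Q$ and give $N$ the quotient metric. We first show that $\theta$ is bounded. The $p_i$ are regular, hence bounded. So $|\theta(v)|$ is bounded by a constant times the spectral radius of $\theta(v)$.

Suppose there are unit vectors $v_k\in\V$, at points of $M^\circ$ converging in $M$, such that an eigenvalue $\lambda_k$ of $\theta(v_k)$ of largest modulus tends to infinity. In a local leaf space, the geodesics $c_k$ with initial velocity $v_k$ are defined on a fixed disc. Each remains in its fiber, since the fibers are totally geodesic and closed in $M$.

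Vary $c_k$ through geodesics tangent to $\V$. The image of the resulting Jacobi field under $df$ is constant. Modulo $\V$, and after parallel transport, these Jacobi fields therefore give \emph{invertible} matrices $J_k(t)$ with
\[
J_k(0)=1,\qquad J_k'(0)=\theta(v_k),\qquad J_k''=R_k(t)J_k,
\]
where the curvature terms $R_k$ are uniformly bounded. A subsequence of $J_k(t/\lambda_k)$ converges locally uniformly on $\C$ to $1+t\theta_\infty$, where $\theta_\infty$ has the eigenvalue $1$. The determinant of the limit is $1$ at $t=0$ and $0$ at $t=-1$. This contradicts Hurwitz's theorem.

So the Gauss map of $\V$ has locally bounded derivative outside a proper analytic subset. It is locally Lipschitz, and extends holomorphically to $M$. This gives the foliation.

On a relatively compact transversal, the number of isolated points in a fiber of the meromorphic map $f$ is bounded. So, in a fixed finite atlas, the leaves in $M^\circ$ have a bounded number of plaques. This number is lower semicontinuous, so the bound holds for all leaves. They are therefore compact with finite holonomy \cite{Eps}, and the leaf space is an orbifold.

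The fundamental group of $Z$ is a quotient of $\Gamma$. The sections $f^*s$ descend to pluricanonical forms on $Z$, so $K_Z$ is big by Lemma~\ref{lem:big}.
\end{proof}

After a finite cover of $M$, and the corresponding cover of $Z$, the $p_i$ descend to projectors of $TZ$. Their kernels are integrable, being generically parallel for $\beta$. Let $T_1$ be the image of $p_1$, and $r$ its rank. We now obtain the Chern class identity familiar from holomorphic projective connections \cite{KO}.

\begin{lemma}\label{lem:chern}
We have $2(r+1)\,\mathrm{ch}_2(T_1)=c_1(T_1)^2$ in $H^2(Z,\Omega^2)$.
\end{lemma}
\begin{proof}
Over an orbifold chart $\Sigma$ of $Z$, the holonomy cover is a proper submersion $\varpi\colon U\to\Sigma$ with connected fibers. A point $x\in U$ and a linear splitting $h\colon N_x\to Q_x$ define a torsion-free connection at the point $\varpi(x)$. Its Hessian on a function $\phi$ is
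\[
(w,w')\longmapsto\nabla d(\phi\circ\varpi)(hw,hw').
\]
Adding $k\colon N_x\to\V_x$ to $h$ changes this connection by $\theta(kw)w'+\theta(kw')w$. By Lemma~\ref{lem:umbilic}, that tensor has the form
\begin{equation}\label{eq:change}
\sum_i\bigl(\alpha_i(w)\,p_iw'+\alpha_i(w')\,p_iw\bigr),\qquad\alpha_i\in T^*\Sigma .
\end{equation}

The class of the connection modulo the tensors \eqref{eq:change} is a holomorphic function of $x$. On each compact fiber it takes values in a fixed affine space, so it is constant there. Thus $Z$ carries local holomorphic connections which differ by tensors of the form \eqref{eq:change}.

Compose these connections with $p_1$ to get local connections on $T_1$. They differ by $w'\mapsto\alpha_1(w)w'+\alpha_1(w')p_1w$. This expression determines $\alpha_1$, so the forms $\alpha_1$ define a class $c\in H^1(Z,\Omega^1)$. The Atiyah class of $T_1$ is
\[
a=c\otimes1+p_1\otimes c|_{T_1},\qquad \tr a=rc+c\circ p_1 .
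\]

The bundle $T_1$ is the normal bundle of the foliation $\ker p_1$. Its Bott connection shows that $\tr a$ restricts to zero on $\ker p_1$; compare \cite{Bea}. Hence $c=c\circ p_1$ and $\tr a=(r+1)c$. The same calculation as for projective space gives
\[
\tr(a\wedge a)=rc^2+2c^2-c^2=(r+1)c^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alternative}]
By Lemma~\ref{lem:point}, it remains to reach a contradiction under the assumptions of this section. The orbifold $Z$ is Moishezon. Blow it up to a projective orbifold $Z'$ as in (C); this does not change the fundamental group. The exceptional divisors of $Z'\to Z$ lie in the stable base locus of $K_{Z'}$, so they have $L$-degree zero. By (C), the pullback of $TZ$ is $L$-semistable of negative slope. So is its summand $T_1$.

Give $\OO\oplus T_1$ the nilpotent Higgs field $p_1\colon\OO\to T_1\otimes\Omega^1$. An invariant subsheaf of rank at most $r$ lies in $T_1$, and $\mu(T_1)<\mu(\OO\oplus T_1)$. So this Higgs bundle is $L$-stable on $Z'$, with a uniform gap. It remains stable for the K\"ahler class $L+\varepsilon\beta_0$ with $\varepsilon$ small, because slopes of subsheaves are bounded above against each class $L^i\beta_0^{d-1-i}$.

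By Lemma~\ref{lem:chern} and (D), its endomorphism Higgs bundle corresponds to a semisimple representation of an abelian group. It is therefore a sum of Higgs bundles of rank one. But its Higgs field is nilpotent and nonzero, a contradiction.
\end{proof}

\section{Linearization along the positive directions}\label{sec:linear}

\begin{proposition}\label{prop:linear}
Suppose $y\colon\Mt\to Y$ is a basic holomorphic submersion to a vector space, equivariant for an action of $\Gamma$ by translations. Suppose that $Q^+=\ker dy\subset Q$ is nonzero, with $\mu^-(Q^+)>0$ for some polarization. Then $y$ is the first component of a standard affine structure transverse to $\F$.
\end{proposition}

The constant vector fields on $Y$ lift to smooth vector fields on the compact manifold $M$. So $y$ is a trivial smooth fiber bundle, with connected and simply connected fibers. Since $M$ is compact, some subgroup $\Gamma_0\subset\Gamma$ maps isomorphically onto a lattice of $Y$. Let $T=Y/\Gamma_0$.

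The first part of the next lemma is an equivariant form of a theorem of Matsushima and Morimoto \cite{Mat,Mor}.

\begin{lemma}\label{lem:torus}
\begin{enumerate}
\item A $\Gamma$-equivariant holomorphic vector bundle on $Y$ with an invariant holomorphic connection is isomorphic to $Y\times W$, for a linear representation $W$ of $\Gamma$.
\item If the flat line bundle on $M$ defined by a character $\chi$ has nonzero degree, then $H^1(\Gamma,\OO(Y)\otimes\chi)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\mathfrak r$ be the algebra of invariant endomorphisms of the bundle. It is finite-dimensional, since $T$ is compact. Let $\mathfrak s$ be the Lie algebra spanned by $\mathfrak r$ and the covariant derivatives $D_v$, for $v\in Y$. Conjugation by the units of $\mathfrak r$ defines an algebraic subgroup $H\subset\GL(\mathfrak s)$.

By parallel transport, each translation of $Y$ lifts to an automorphism of the bundle commuting with $\Gamma$. The lift is unique up to a unit of $\mathfrak r$. Conjugation by these lifts gives a holomorphic homomorphism from $Y$ to the affine algebraic group $N(H)/H$, where $N(H)$ is the normalizer of $H$.

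Since $\Gamma$ is abelian, its elements are such lifts, and they act trivially on $\mathfrak s$. So the homomorphism factors through $T$ and is trivial. Differentiating, we find a linear map $b\colon Y\to\mathfrak r$ such that each $D_v-b(v)$ is central in $\mathfrak s$. The connection $D-b$ is flat and invariant, which proves (1).

(2) We have $H^i(\Gamma_0,\OO(Y)\otimes\chi)=H^i(T,L_\chi)$, where $L_\chi$ is the flat line bundle on $T$ defined by $\chi$. These groups vanish unless $L_\chi$ is holomorphically trivial. In that case, multiplying by the exponential of a linear function on $Y$, we may assume that $\chi$ is trivial on $\Gamma_0$. This does not change the degree on $M$, so $\chi\ne1$. Translations act trivially on $H^i(T,\OO)$, so $\Gamma/\Gamma_0$ acts on these groups by the nontrivial character $\chi$. In either case the Hochschild--Serre spectral sequence gives the vanishing.
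\end{proof}

Write $Q^{\ge s}$ for the Harder--Narasimhan filtration of $Q$. Since $Q/Q^+$ is trivial, all slopes are nonnegative and $Q^+$ is the part of positive slope.

\begin{lemma}\label{lem:filtration}
The $Q^{\ge s}$ are parallel subbundles. Every tensor $Q^{\otimes k}\to Q$ maps $Q^{\ge s_1}\otimes\dots\otimes Q^{\ge s_k}$ into $Q^{\ge s_1+\dots+s_k}$. The graded piece of slope $s>0$ is the pullback of $Y\times W_s$, for a representation $W_s$ of $\Gamma$ whose characters all have degree $s$.
\end{lemma}
\begin{proof}
Since $\mu^-(Q)\ge0$, Lemma~\ref{lem:tensor} kills the second fundamental forms $Q^{\ge s}\otimes Q\to Q/Q^{\ge s}$. It also gives the assertion about tensors.

In particular, the curvature of each graded piece vanishes on vectors tangent to the fibers of $y$. These fibers are connected and simply connected. So the piece descends, with its connection, to an equivariant bundle on $Y$, and Lemma~\ref{lem:torus} applies. Each character of $W_s$ occurs both as a subrepresentation and as a quotient, so semistability forces its degree to be $s$.
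\end{proof}

The polynomial maps in the next lemma are of the kind familiar from normal forms for contractions.

\begin{lemma}\label{lem:model}
There are a $\Gamma$-equivariant tower of holomorphic affine bundles
\[
X=X_m\to X_{m-1}\to\dots\to X_0=Y,
\]
whose translation bundles are the pullbacks of the $Y\times W_s$, and an equivariant holomorphic submersion $\Mt\to X$ over $Y$ which defines $\F$. The fibers of $X\to Y$ carry an invariant holomorphic family of affine connections, all of whose exponential maps are biholomorphisms.
\end{lemma}
\begin{proof}
In a local leaf space, the fibers of $y$ are totally geodesic. At a point $x$, take normal coordinates $u^k$ on the fiber, adapted to the filtration of $Q^+_x$. Give $u^k$ the corresponding slope $s_k>0$ as its weight.

The Taylor coefficients of the Christoffel symbols in normal coordinates are components of tensors on $M$. By Lemma~\ref{lem:filtration}, the symbol $\Gamma^k_{ij}(u)$ is therefore a polynomial of weighted degree at most $s_k-s_i-s_j$. So the connection of the fiber extends to a polynomial connection on the whole vector space $Q^+_x$.

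The geodesic equation $\ddot u^k=-\Gamma^k_{ij}(u)\dot u^i\dot u^j$ involves, on the right, only coordinates of weight less than $s_k$. Solving in order of increasing weight gives
\[
\exp_a(v)^k=a^k+v^k+\bigl(\text{a polynomial in the $a^j,v^j$ with $s_j<s_k$}\bigr).
\]
So every $\exp_a$ is a polynomial automorphism, depending holomorphically on $a$ and $x$.

It follows that the change of normal coordinates between nearby points $x,x'$ of a fiber extends to a global isomorphism $Q^+_{x'}\to Q^+_x$ of these polynomial connections. In each weight, this isomorphism is linear in the coordinates of that weight, plus a function of the coordinates of lower weight.

The fiber $y^{-1}(y_0)$ is connected and simply connected. So these isomorphisms identify all its spaces $Q^+_x$ with one space $X_{y_0}$, and the normal charts glue to a map $y^{-1}(y_0)\to X_{y_0}$. Local holomorphic sections of $y$ make $X=\bigsqcup X_{y_0}$ a holomorphic fiber bundle over $Y$. Forgetting coordinates in order of decreasing weight gives the tower. The construction is canonical, hence equivariant.
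\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
We first construct an invariant holomorphic section of $X\to Y$. Suppose we have one for $X_{j-1}$. Over it, $X_j$ is an equivariant affine bundle on the Stein manifold $Y$. The obstruction to an invariant section lies in $H^1(\Gamma,\OO(Y)\otimes W_s)$ for some $s>0$. This group vanishes by Lemma~\ref{lem:torus}.

The fiberwise exponential map along the section identifies $X$ equivariantly with a vector bundle on $Y$. That bundle is filtered, with graded pieces $Y\times W_s$. For $s\ne s'$, the characters of $\operatorname{Hom}(W_s,W_{s'})$ have nonzero degree. So the filtration splits, again by Lemma~\ref{lem:torus}. Thus $X\cong Y\times V$ with $V=\bigoplus W_s$.

An eigenform on $V$ defines a nonzero section of a line bundle of positive degree on $M$. It must vanish somewhere, so the structure is standard.
\end{proof}

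We can now prove the four theorems.

\begin{proof}[Proof of Theorems~\ref{thm:foliated} and~\ref{thm:main}]
We may assume that $\Gamma$ is abelian. We use induction on $q$, the case $q=0$ being trivial. By Proposition~\ref{prop:alternative}, we may assume that $Q$ has a positive subbundle $K$. Fix a polarization with $\mu^-(K)>0$.

By induction, after a finite cover, $\F_K$ has a transverse standard affine structure $(y,z)\colon\Mt\to Y\times V'$. By condition (3) of the definition, each character of $V'$ defines the line bundle of a nonzero effective divisor. So it has positive degree for \emph{every} polarization, in particular for ours.

Now $\ker dy\subset Q$ is an extension of the flat bundle of $V'$ by $K$. Hence $\mu^-(\ker dy)>0$, and Proposition~\ref{prop:linear} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Pass to a finite cover with a standard affine structure. If $V=0$, the cover is parallelized by commuting vector fields, so it is a torus. Otherwise its anticanonical bundle is the flat bundle of $\det V$, which is the line bundle of a nonzero effective divisor. Then the canonical bundle has negative degree and is not pseudoeffective. Finally, a holomorphic Riemannian metric trivializes $K_M^2$.
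\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
Pass to a finite cover with a standard affine structure and with $\Gamma$ trivial or infinite cyclic. Since $\Gamma$ contains a lattice of $Y$, we have $Y=0$ and $V=\C^n$. The characters of $V$ have positive degree, so they are nontrivial. Hence $\Gamma=\langle\gamma\rangle$ is infinite. The degree of a character $\chi$ is a fixed multiple of $\log|\chi(\gamma)|$. So, inverting $\gamma$ if necessary, it acts on $V$ as a contraction.

Choose a logarithm of this contraction. It is a linear vector field on $V$ commuting with $\gamma$, so it lifts to a complete vector field on $\Mt$. Suppose $z(x)=0$ for some $x$. Then the flow extends a local inverse of $z$ to all of $V$. So $z$ is bijective and $\gamma$ fixes $x$, which is absurd.

Thus $z$ takes values in $V\setminus\{0\}$, which the real flow identifies with $\R\times S^{2n-1}$. Correspondingly $\Mt=\R\times\Sigma$, where $\Sigma\to S^{2n-1}$ is a local diffeomorphism, and $\gamma$ adds $1$ to the first coordinate. So $M$ fibers over a circle with fiber $\Sigma$, and $\Sigma$ is compact and simply connected. It follows that $n\ge2$ and $\Sigma=S^{2n-1}$. Therefore $M=(V\setminus\{0\})/\langle\gamma\rangle$.
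\end{proof}

\section{Conclusion}\label{sec:conclusion}

It is natural to ask what happens for nilpotent fundamental groups. Our proof does not cover them: Lemma~\ref{lem:torus} uses commutativity in an essential way, since a Heisenberg group can preserve a line bundle with a curved connection.

The same phenomenon settles another question. Dumitrescu and McKay \cite[\S2]{DM} conjectured that if a finite-dimensional Lie algebra of holomorphic vector fields has a dense open orbit and preserves a holomorphic affine connection, then it preserves a locally homogeneous one. They proved this for abelian Lie algebras. It fails in dimension three.

\begin{example}
On $\C^3$, the fields $\partial_x$, $\partial_y+xw\partial_w$ and $w\partial_w$ span a Heisenberg algebra with dense open orbit $\{w\ne0\}$. It preserves the connection given by
\[
\nabla(\partial_x+yw\partial_w)=\nabla\partial_y=0,\qquad\nabla\partial_w=-y\,dx\otimes\partial_w .
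\]
Suppose it preserved a locally homogeneous connection. The germs of Killing fields at the origin would form a finite-dimensional transitive Lie algebra containing it, graded by $w\partial_w$. By transitivity, its part of degree $-1$, made of fields $h(x,y)\partial_w$, would be nonzero. On this finite-dimensional module the commutator $w\partial_w=[\partial_x,\partial_y+xw\partial_w]$ would act by $-1$. This is impossible, since a commutator has trace zero.
\end{example}

It remains open whether a compact complex manifold with a holomorphic affine connection, trivial canonical bundle and nilpotent fundamental group must be finitely covered by a nilmanifold.

\begin{thebibliography}{99}
\bibitem{Bea} A. Beauville, \emph{Complex manifolds with split tangent bundle}, Complex analysis and algebraic geometry, de Gruyter, 2000, 61--70.
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.
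\bibitem{BD16} I. Biswas and S. Dumitrescu, \emph{Holomorphic affine connections on non-K\"ahler manifolds}, Internat. J. Math. \textbf{27} (2016), arXiv:1602.04677.
\bibitem{BD19} I. Biswas and S. Dumitrescu, \emph{Holomorphic Riemannian metric and the fundamental group}, Bull. Soc. Math. France \textbf{147} (2019), arXiv:1804.03014.
\bibitem{BDM} I. Biswas, S. Dumitrescu and B. McKay, \emph{Cartan geometries on complex manifolds of algebraic dimension zero}, \'Epijournal G\'eom. Alg\'ebrique \textbf{3} (2019), Art. 19.
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.
\bibitem{Bru} L. Bruasse, \emph{Harder--Narasimhan filtration on non K\"ahler manifolds}, Internat. J. Math. \textbf{12} (2001), 579--594.
\bibitem{Cam} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.
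\bibitem{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.
\bibitem{Du09} S. Dumitrescu, \emph{Une caract\'erisation des vari\'et\'es complexes compactes parall\'elisables admettant des structures affines}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009), arXiv:0901.4481.
\bibitem{Du11} S. Dumitrescu, \emph{Meromorphic almost rigid geometric structures}, Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 32--58.
\bibitem{DM} S. Dumitrescu and B. McKay, \emph{Affine connections on complex manifolds of algebraic dimension zero}, Mosc. Math. J. \textbf{16} (2016), arXiv:1508.00373.
\bibitem{Eps} D. B. A. Epstein, \emph{Foliations with all leaves compact}, Ann. Inst. Fourier \textbf{26} (1976), 265--282.
\bibitem{FGH} D. Fried, W. Goldman and M. Hirsch, \emph{Affine manifolds with nilpotent holonomy}, Comment. Math. Helv. \textbf{56} (1981), 487--523.
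\bibitem{Gro} M. Gromov, \emph{Rigid transformations groups}, G\'eom\'etrie diff\'erentielle, Travaux en Cours \textbf{33}, Hermann, 1988, 65--139.
\bibitem{Gue} H. Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. \textbf{3} (2016), 508--542.
\bibitem{GT} H. Guenancia and B. Taji, \emph{Orbifold stability and Miyaoka--Yau inequality for minimal pairs}, Geom. Topol. \textbf{26} (2022), 1435--1482.
\bibitem{IKO} M. Inoue, S. Kobayashi and T. Ochiai, \emph{Holomorphic affine connections on compact complex surfaces}, J. Fac. Sci. Univ. Tokyo \textbf{27} (1980), 247--264.
\bibitem{Jac} N. Jacobson, \emph{A note on automorphisms and derivations of Lie algebras}, Proc. Amer. Math. Soc. \textbf{6} (1955), 281--283.
\bibitem{Kem} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.
\bibitem{KO} S. Kobayashi and T. Ochiai, \emph{Holomorphic projective structures on compact complex surfaces}, Math. Ann. \textbf{249} (1980), 75--94.
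\bibitem{Lam} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier \textbf{49} (1999), 263--285.
\bibitem{Mat} Y. Matsushima, \emph{Fibr\'es holomorphes sur un tore complexe}, Nagoya Math. J. \textbf{14} (1959), 1--24.
\bibitem{Mee} L. Meersseman, \emph{A new geometric construction of compact complex manifolds in any dimension}, Math. Ann. \textbf{317} (2000), 79--115.
\bibitem{Mor} A. Morimoto, \emph{Sur la classification des espaces fibr\'es vectoriels holomorphes sur un tore complexe admettant des connexions holomorphes}, Nagoya Math. J. \textbf{15} (1959), 83--154.
\bibitem{Nom} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960), 105--120.
\bibitem{OV} L. Ornea and M. Verbitsky, \emph{Mall bundles and flat connections on Hopf manifolds}, arXiv:2205.14062.
\bibitem{RR} S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. \textbf{36} (1984), 269--291.
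\bibitem{Ros} M. Rosenlicht, \emph{A remark on quotient spaces}, An. Acad. Brasil. Ci. \textbf{35} (1963).
\bibitem{Si88} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988), 867--918.
\bibitem{Si11} C. Simpson, \emph{Local systems on proper algebraic $V$-manifolds}, Pure Appl. Math. Q. \textbf{7} (2011), 1675--1759.
\bibitem{Tsu} H. Tsuji, \emph{Existence and degeneration of K\"ahler--Einstein metrics on minimal algebraic varieties of general type}, Math. Ann. \textbf{281} (1988), 123--133.
\bibitem{Wlo} J. W{\l}odarczyk, \emph{Resolution of singularities of analytic spaces}, Proceedings of G\"okova Geometry-Topology Conference 2008, 31--63.
\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.
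\bibitem{Zeg} A. Zeghib, \emph{Geodesic foliations in Lorentz $3$-manifolds}, Comment. Math. Helv. \textbf{74} (1999), 1--21.
\end{thebibliography}
\end{document}
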